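\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prior}{Theorem}
\renewcommand{\theprior}{\Alph{prior}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ave}[1]{\langle #1\rangle}

\begin{document}
\title{Sparse Bounds for a Two-Sided Carleson Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For two arbitrary real functions $N$ and $M$, consider the operator
$$
T_{N,M}f(x)=\sum_{y\neq x}\frac{e^{2\pi i(N(x)+M(y))(x-y)}}{x-y}\,f(y).
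$$
We prove that its maximal truncations satisfy $(r,r)$ sparse bounds for every $r>1$, uniformly in $N$ and $M$, on the integers and on the line. In particular it is bounded on $L^p(w)$ for $1<p<\infty$ and $w\in A_p$. The case $M=0$ is the Carleson--Hunt theorem, and the case $N(x)=-M(x)=\alpha x$ is the discrete quadratic phase Hilbert transform. The proof combines martingale estimates with inverse theorems from additive combinatorics.
\end{abstract}
\maketitle

\section{Introduction}

Write $e(t)=e^{2\pi it}$. Given arbitrary functions $N,M:\Z\to\R$, we study
$$
T_{N,M}f(x):=\sum_{y\ne x}\frac{e\big((N(x)+M(y))(x-y)\big)}{x-y}\,f(y)
$$
and its analogue on $\R$. The frequency now depends on both variables. If $M=0$ this is the linearized Carleson operator, and if $N=0$ it is the adjoint of one. These cases are governed by a classical result.

\begin{prior}[Carleson \cite{Ca}, Hunt \cite{Hu}]
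For $1<p<\infty$, the operators $T_{N,0}$ are bounded on $L^p$, uniformly in $N$.
\end{prior}

The choice $N(x)=\alpha x$, $M(y)=-\alpha y$ gives the quadratic phase Hilbert transform
$$H^\alpha f(x)=\sum_{t\neq0}\frac{e(\alpha t^2)f(x-t)}{t}.$$
To describe what is known for it, we recall sparse bounds. A family $\cS$ of intervals, in $\Z$ or $\R$, is sparse if there are disjoint sets $E_S\subset S$ with $|E_S|\ge|S|/10$. Let $\ave{f}_I$ be the mean of $f$ over $I$, let $\ave f_{I,r}=\ave{|f|^r}_I^{1/r}$, and put
$$
\Lambda_{\cS,r,s}(f,g):=\sum_{S\in\cS}|S|\,\ave f_{S,r}\ave g_{S,s}.
$$
We write $\|T:(r,s)\|$ for the least $C$ such that $\ave{|Tf|,|g|}\le C\sup_{\cS}\Lambda_{\cS,r,s}(f,g)$ for all bounded, compactly supported $f,g$.

\begin{prior}[Kesler and Mena Arias \cite{KM}]
For some $r\in(1,2)$, the norms $\|H^\alpha:(r,r)\|$ are bounded uniformly in $\alpha$.
\end{prior}

We show that no assumption on $N$ or $M$ is needed. Define
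$$
\cC_Mf(x):=\sup_{\lambda\in\R}\ \sup_{0<a<b}\Big|\sum_{a<|x-y|<b}\frac{e\big((\lambda+M(y))(x-y)\big)}{x-y}\,f(y)\Big|.
$$
On $\R$ we take $M$ measurable and replace the sum by an integral. This operator dominates all truncations of all the $T_{N,M}$.

\begin{theorem}\label{main}
On $\Z$ and on $\R$, for every $1<r\le2$,
$$
\sup_M\|\cC_M:(r,r)\|\lesssim (r-1)^{-C}.
$$
\end{theorem}

Neither exponent can be lowered to $1$. A $(1,s)$ bound gives weak type $(1,1)$ \cite[Appendix B]{CCDO}. Applied to $T_{N,0}$, or to the adjoint of $T_{0,M}$, this would contradict Kolmogorov's divergent Fourier series.

A sparse form is at most a constant times $\int(\mathcal M|f|^r)^{1/r}(\mathcal M|g|^r)^{1/r}$, where $\mathcal M$ is the Hardy--Littlewood maximal function. The openness of the $A_p$ classes then gives the first part of the following corollary. The second part follows from the first by Plancherel's theorem in $z$.

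\begin{corollary}
For $1<p<\infty$ and $w\in A_p$, the operators $\cC_M$ are bounded on $L^p(w)$, uniformly in $M$. The operators
$$
f\mapsto\int_{a<|t|<b}f\big(x-t,\ z-t\,(N(x)+M(x-t))\big)\,\frac{dt}t
$$
are bounded on $L^2(\R^2)$, uniformly in $a,b$ and in the measurable functions $N,M$.
\end{corollary}

The last family contains both the Hilbert transform along the parabola and the Hilbert transforms along one-variable vector fields.

Carleson's theorem has been extended to polynomial phases by Lie \cite{Lie} and Zorin-Kranich \cite{ZK}, and to axiomatically defined phases in \cite{BDJST}. Discrete operators with polynomial phases without linear term are treated in \cite{KR,Kr}. In all of these results, once the output variable is fixed, the phase belongs to a prescribed structured family. Here the phase is essentially $N(x)y+M(y)x$, which is an arbitrary function of either variable when the other is fixed. There are also new approximate symmetries. If $n(x)=a\{\alpha x\}$ and $m(y)=-\alpha\lfloor ay\rfloor$, then $n(x)y+m(y)x\equiv\{\alpha x\}\{ay\}$ modulo $1$ on $\Z^2$. So adding $(n,m)$ to $(N,M)$ changes the kernel by a harmless factor. These are the obstructions of quadratic Fourier analysis.

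The operator is also a basic test case for the tetrahedral Hilbert transform. Put $x=x_1+x_2$ and $y=y_1+y_2$. Then $e(N(x)y+M(y)x)$ is a product of four functions, each omitting one of the four variables. Thus $T_{N,M}$ stands to the tetrahedral form as Carleson's operator stands to the triangular one. For the tetrahedral form, the bound of Durcik, Kova\v c and Thiele \cite{DKT} grows like a power of the number of scales. Bounds for the triangular and trilinear Hilbert transforms have recently been announced \cite{O1,O2}, and a curved tetrahedral form is studied in \cite{DFR}. We do not use these results, and we know of no way to deduce from them even the $L^2$ boundedness of $T_{N,M}$.

Inverse theorems were first used to find cancellation in singular integrals of this complexity by Tao \cite{Tao}. Our one deep input is an inverse theorem that rests on the work of Gowers \cite{Go} and Sanders \cite{Sa}. We also adapt the tile selection and $TT^*$ argument of Fefferman \cite{Fe}, the notion of size of Lacey and Thiele \cite{LT}, the Riesz product proof of Chang's lemma \cite{Ch}, and Petermichl's averaging of dyadic shifts \cite{Pe}. Carleson's theorem is not assumed.

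The following questions are not settled here.
\begin{enumerate}
\item Phases $P_x(y)+Q_y(x)$ with $P_x,Q_y$ polynomials of higher degree. In particular, Theorem \ref{main} does not include the supremum over $\alpha$ of $H^\alpha$.
\item Higher dimensions and general Calder\'on--Zygmund kernels.
\item The tetrahedral Hilbert transform itself.
\end{enumerate}

In \S2 we reduce to a martingale model and recall the inverse theorem. In \S3 we split the model into levels and derive the theorem from two estimates. The first, proved in \S4, bounds level $j$ with a loss of a power of $j$. The second, proved in \S5, gains a factor $2^{-cj}$.

\section{Preliminaries}

The letters $C,c$ denote positive absolute constants, $\T=\R/\Z$, and $\|t\|$ is the distance from $t$ to $\Z$.

\subsection*{The model}
From now on an \emph{interval} is a set $[i4^j,(i+1)4^j)\cap\Z$ with $j\ge0$. The parent of $J$ is $\hat J$. If $|I|\ge4$, let $h_I$ and $\tilde h_I$ take the values $(1,1,-1,-1)$ and $(1,-1,-1,1)$ on the four children of $I$.

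A \emph{staged function} on an interval $Q$ is a function $f:Q\to\mathbb C$ with $|f|\le1$, together with the following data. For each $x$ we are given a possibly empty run of consecutive members of the chain $\{I:x\in I\subset Q,\ |I|\ge4\}$. We say that $x$ is \emph{active} at these intervals, and $f_I$ denotes $f$ restricted to the points active at $I$. The mean $\ave{|f|}_I$ counts all points of $I$, active or not.

A \emph{part} of $f$ is obtained by shortening each run to a subrun, and setting $f(x)=0$ if the run becomes empty. We write $f=\sum f^i$ when $f_I=\sum f^i_I$ for all $I$. To restrict $f$ to a smaller interval, discard the intervals not contained in it.

Fix $N,M:\Z\to\T$ and put $k(x,y)=e(N(x)y+M(y)x)$. Define
$$
B_I(f,g):=\frac1{|I|}\sum_{x,y\in I}f_I(x)h_I(x)\,k(x,y)\,g_I(y)\tilde h_I(y),\qquad B_\cJ(f,g):=\sum_{I\in\cJ}|B_I(f,g)|.
$$
We omit $\cJ$ when it contains all intervals. In estimating $B_\cJ$ we only use that $h_I,\tilde h_I$ are bounded by $1$, constant on children and of mean zero. Hence every statement has a \emph{mirror image}, with $(x,N,f)$ and $(y,M,g)$ exchanged. The \emph{size}
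$$s_I(f;y):=\max_{\hat J=I}|\ave{f_I\,k(\cdot,y)}_J|$$
satisfies
\begin{equation}\label{triv}
s_I(f;y)\le4\ave{|f|}_I,\qquad |B_I(f,g)|\le\sum_{y\in I}|g_I(y)|\,s_I(f;y).
\end{equation}

\begin{theorem}\label{model}
Let $f,g$ be staged on $Q$, and let $\sigma,\sigma'\in(0,1]$. If $\ave{|f|}_I\le\sigma$ and $\ave{|g|}_I\le\sigma'$ for all $I\in\cJ$, then
$$B_\cJ(f,g)\lesssim\sigma\sigma'\log^C(e/\sigma\sigma')\,|Q|.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{model}]
First, Theorem \ref{model} holds on $\R$, for measurable data, finite $\cJ$, and any affine image of the $4$-adic grid. Indeed, an affine change of variables only rescales $N,M$ and multiplies $f,g$ by unimodular functions. For data constant on small grid intervals, the integrals are limits of Riemann sums over $4^{-i}\Z$. General data are almost everywhere limits of such data; for $f,g$ use conditional expectations, which preserve the hypotheses.

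Next, fix a grid and finitely many scales, and drop the normalization $|f|,|g|\le1$. Start with the intervals of the top scale. Let the stopping children of $P$ be the maximal $I\subset P$ with $\ave f_{I,r}>4\ave f_{P,r}$ or $\ave g_{I,r}>4\ave g_{P,r}$. The stopping intervals form a sparse family $\cS$. Let $\cJ$ consist of the intervals whose smallest stopping ancestor is $P$, and normalize $\ave f_{P,r}=\ave g_{P,r}=1$. Splitting into level sets, write $f=\sum_{i\ge0}2^if^i$ with $|f^i|\le1$ and $\ave{|f^i|}_I\lesssim2^{-ir}$ on $\cJ$. Do the same for $g$. Then
$$
B_\cJ(f,g)\lesssim\sum_{i,l\ge0}2^{(i+l)(1-r)}(1+i+l)^C|P|\lesssim(r-1)^{-C}|P|.
$$
Hence $B(f,g)\lesssim(r-1)^{-C}\Lambda_{\cS,r,r}(f,g)$.

Now linearize $\cC_M$ by functions $\lambda(x),a(x),b(x)$ of finite range. Up to unimodular functions of one variable, the oscillating factor is $k$ with $N=-\lambda$. Declare the output variable $x$ active at $I$ when $a(x)\le|I|\le b(x)$. Let
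$$\varphi(s)=\int h_{[0,1)}(z+s)\tilde h_{[0,1)}(z)\,dz,\qquad \Phi(s)=\int_0^s\varphi.$$
Then $\varphi$ is odd and bounded, and $\Phi(s)=1/8$ for $s\ge1$. Average the kernel $\sum_{a\le|I|\le b}|I|^{-1}h_I(x)\tilde h_I(y)$ over translations of the grid, and integrate over dilations by $\rho\in[1,4)$ against $d\rho/\rho$. With $t=x-y$, the result is
$$
\int_a^b\varphi(t/\ell)\frac{d\ell}{\ell^2}=\frac{\Phi(|t|/a)-\Phi(|t|/b)}{t}=\frac{\one_{a<|t|<b}}{8t}+O\big(a^{-1}\one_{|t|\le a}+b^{-1}\one_{|t|\le b}\big).
$$
The error is controlled by $\mathcal M$, which has a $(1,1)$ sparse bound. This proves the theorem on $\R$.

On $\Z$, take $\lambda,M$ with values in $[0,1)$, and extend all functions to be constant on each $[x,x+1)$. At the points $x+s$, $y+s'$, the discrete and continuous oscillating factors differ by $e((\lambda(x)+M(y))(s-s'))$. The power series of the reciprocal of this factor is an absolutely summable combination of products of bounded functions of $x+s$ and of $y+s'$. The remaining discrepancy between the kernels is controlled by $\mathcal M$. Finally, on both $\Z$ and $\R$, the quantity $\sup_\cS\Lambda_{\cS,r,r}(f,g)$ is comparable to the $L^1$ norm of $\sup_{I\ni x}\ave f_{I,r}\ave g_{I,r}$, where $I$ ranges over all intervals \cite{CDO}. So the bound transfers.
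\end{proof}

\subsection*{Pairs and uniformity}
Let $D\ge2$. Two functions $n,m:\Z\to\T$ form a \emph{$D$-pair} if there are $u,v:\Z\to[-1,1]^{\lfloor D\rfloor}$ with
$$
n(x)y+m(y)x\equiv u(x)\cdot v(y)\pmod1 .
$$
In that case
\begin{equation}\label{factor}
k(x,y)=e\big((N-n)(x)\,y\big)\;e\big((M-m)(y)\,x\big)\;e\big(u(x)\cdot v(y)\big).
\end{equation}
We say that $f$ is \emph{$R$-adapted} to the pair if $\|N(x)-n(x)\|\le R/|I|$ whenever $x$ is active at $I$. For $g$ the condition is $\|M(y)-m(y)\|\le R/|I|$.

We need two elementary facts.
\begin{itemize}
\item[(P1)] If $\xi_1,\dots,\xi_d\in\T$ and $\kappa_s:\Z\to\{0,\pm1\}$ are arbitrary, then $(n,m+\sum_s\kappa_s\xi_s)$ is a $(D+d)$-pair. This is because $\kappa_s(y)\xi_sx\equiv\kappa_s(y)\{\xi_sx\}$.
\item[(P2)] If $|w(y)|_\infty\le t/D$, the exponential series gives
$$e(u(x)\cdot w(y))=1+\sum_ic_i\phi_i(x)\psi_i(y),\qquad |\phi_i|,|\psi_i|\le1,\quad \sum|c_i|\le e^{2\pi t}-1.$$
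\end{itemize}

A set $X\subset I$ is \emph{$\gamma$-uniform} in $I$ if, for every function $c$ with $|c|\le\one_X$,
$$
\sum_{y\in I}\sup_{\xi\in\T}\Big|\frac1{|I|}\sum_{x\in I}c(x)\,e\big(N(x)y+\xi x\big)\Big|\le\gamma|I|.
$$
For sets of points $y$ use the mirror image. Subsets of $\gamma$-uniform sets are $\gamma$-uniform, and every set is $1$-uniform.

The next result is the scalar case of \cite[Lemma A.1]{LSS}. It is a consequence of the Balog--Szemer\'edi--Gowers theorem and Sanders' form of the Bogolyubov--Ruzsa lemma \cite{Sa}.

\begin{prior}\label{LSS}
Let $X\subset I$ and $0<\kappa<1/2$. Suppose that at least $\kappa|I|^3$ quadruples in $X^4$ satisfy
$$x_1+x_2=x_3+x_4,\qquad\|N(x_1)+N(x_2)-N(x_3)-N(x_4)\|\le1/|I|.$$
Then there are $d\le C\log^C(1/\kappa)$, an integer $x_0$ and reals $a_i,\alpha_i,b$ such that
$$n(x)=b+\sum_{i\le d}a_i\{\alpha_i(x-x_0)\}$$
satisfies $\|N(x)-n(x)\|\le C/|I|$ for at least $\exp(-C\log^C(1/\kappa))|I|$ points $x\in X$.
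\end{prior}

\begin{lemma}\label{inverse}
Let $\gamma\le1/2$ and $D=C\log^C(2/\gamma)$. If $X$ is not $\gamma$-uniform in $I$, there are a $D$-pair $(n,m)$ and a set $E\subset X$ with $|E|\ge e^{-D}|I|$ and $\|N-n\|\le\gamma/|I|$ on $E$.
\end{lemma}

\begin{proof}
Let $c$ witness the failure of uniformity, and let $P_y(\xi)$ be the inner average. By Bernstein's inequality, $\sup|P_y|^4\lesssim|I|\int_\T|P_y|^4$. Choose $w\ge\one_I$ on $\Z$ such that $\sum_yw(y)e(ty)$ is $O(|I|)$ and vanishes for $\|t\|>1/|I|$. Then
$$\gamma^4\lesssim\sum_yw(y)\int_\T|P_y|^4.$$
Expanding the fourth power shows that Theorem \ref{LSS} applies with $\kappa\approx\gamma^4$. By pigeonholing and changing $b$, we improve the error $C/|I|$ to $\gamma/|I|$. Put $m(y)=-\sum_i\lfloor a_iy\rfloor\alpha_i$. Then
$$n(x)y+m(y)x\equiv\sum_i\{\alpha_i(x-x_0)\}\{a_iy\}+\psi(y)$$
for some function $\psi$, and $\psi$ costs one more coordinate.
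\end{proof}

\section{Decomposition of the form}

Call $f$ \emph{$\gamma$-uniform} if, for every $I$, the set of points active at $I$ is $\gamma$-uniform in $I$. Call $f$ \emph{$(D,\eps)$-structured} on $Q$ if $f=\sum_Sf^S$, where
\begin{itemize}
\item the parts $f^S$ have disjoint supports;
\item $f^S$ is staged on an interval $Q_S\subset Q$ and is $\eps$-adapted to a $D$-pair $(n_S,m_S)$;
\item $\sum_S|Q_S|\le e^D|Q|$.
\end{itemize}

\begin{proposition}[Structured estimate]\label{SE}
In Theorem \ref{model}, suppose that $Q\in\cJ$ and that $f$ is $(D,1)$-structured. Then
$$B_\cJ(f,g)\lesssim\big(D+\log(e/\sigma\sigma')\big)^3\sigma\sigma'|Q|.$$
\end{proposition}

\begin{proposition}[Uniform estimate]\label{UE}
Let $0<\gamma\le1$. If $f$ is $(D,\gamma)$-structured on $Q$, and both $f$ and $g$ are $\gamma$-uniform, then
$$B(f,g)\lesssim D^C\gamma^c|Q|.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{model}]
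Passing to the maximal intervals of $\cJ$, we may assume $Q\in\cJ$. Fix $j\ge1$ and put $D_j=Cj^C$. Go through the intervals $I\subset Q$ in order of decreasing length. As long as the set of points of $I$ not yet captured fails to be $2^{-j}$-uniform in $I$, apply Lemma \ref{inverse} to it. Declare the points of the resulting set $E$ to be \emph{$j$-captured} at $I$ and at all smaller intervals.

For fixed $j$ the sets $E$ are disjoint, so the intervals used, counted with multiplicity, have total length at most $e^{D_j}|Q|$. For every $I$, the points not $j$-captured at $I$ form a $2^{-j}$-uniform set. If $2^{-j}<1/|Q|$, every point is $j$-captured at $Q$.

The \emph{level} of $x$ at $I$ is the least $j$ for which $x$ is $j$-captured at $I$. It does not increase as $I$ shrinks. So we can form the parts $f^j$, $f^{\ge j}$, $f^{>j}$ on which the level is as indicated. Then $f^j$ is $(D_j,2^{-j})$-structured and $f^{\ge j}$ is $2^{1-j}$-uniform. Decompose $g$ by the mirror construction. We have
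$$
B_\cJ(f,g)\le\sum_{j\ge1}\Big(B_\cJ(f^j,g^{\ge j})+B_\cJ(f^{>j},g^j)\Big).
$$
By the two propositions and their mirror images, the $j$-th term is
$$\lesssim\min\big\{(j+\log(e/\sigma\sigma'))^C\sigma\sigma',\ j^C2^{-cj}\big\}\,|Q|.$$
Use the first bound for $j\le C\log(e/\sigma\sigma')$ and the second for larger $j$.
\end{proof}

\section{Structured estimate}

We first prove a version of Carleson's theorem that allows staging in both variables and gains when the sizes are small.

\begin{lemma}\label{mart}
Let $f,g$ be staged on $Q$, and let $L\ge1$. Suppose that for $I\in\cJ$ we have $\ave{|f|}_I\le\sigma$, and $|\ave{f_I}_J|\le\tau\sigma$ for each child $J$ of $I$. Then
$$
\sum_{I\in\cJ}|I|\,|\ave{f_Ih_I}_I|\,|\ave{g_I\tilde h_I}_I|\lesssim\tau^{1/2}\sigma\big(L\|g\|_1+e^{-L}|Q|\big).
$$
\end{lemma}

\begin{proof}
For $\lambda>0$, let $\Phi(z)=|z|^2$ if $|z|\le\lambda$, and $\Phi(z)=2\lambda|z|-\lambda^2$ otherwise. This function is convex and $2\lambda$-Lipschitz. The numbers
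$$G_I=\sum_{\hat J=I}|J|\Phi(\ave{f_I}_J)-|I|\Phi(\ave{f_I}_I)$$
are nonnegative. If $|\ave{f_I}_J|\le\lambda$ for all children $J$, then $G_I$ is $|I|$ times a variance, so $G_I\ge|I||\ave{f_Ih_I}_I|^2$. Each point changes its activity at most twice. With $f_J=0$ for singletons $J$, telescoping therefore gives, for any interval $P$,
\begin{equation}\label{sq}
\sum_{I\subset P}G_I\le2\lambda\sum_{J\subsetneq P}\sum_{x\in J}|f_{\hat J}(x)-f_J(x)|\le4\lambda\|f\one_P\|_1 .
\end{equation}
Split $\cJ$ into $O(L)$ classes on which $\rho/2<\ave{|g|}_I\le\rho$, and a last class on which $\ave{|g|}_I\le\rho=e^{-L}$. On a maximal interval $P$ of a class, apply \eqref{sq} to $f$ with $\lambda=\tau\sigma$ and to $g$ with $\lambda=4\rho$. By Cauchy--Schwarz the contribution is $\lesssim\tau^{1/2}\sigma\rho|P|$. Except in the last class, $\rho|P|\le2\|g\one_P\|_1$.
\end{proof}

\subsection*{Tiles}
Let $\eta:Q\to\T$ and $0<\delta\le1/16$. Call $(J,\xi)$ \emph{dense} if at least $\delta|J|$ points $y\in J$ satisfy $\|\eta(y)-\xi\|\le1/|J|$. Go through the intervals $J\subset Q$ by decreasing length. Select a dense $(J,\xi)$ whenever $\|\xi-\xi'\|>2/|J|$ for all previously selected $(J',\xi')$ with $J'\supset J$. The selected \emph{tiles} form a family $\cT_\delta$. Their witnessing sets are disjoint, so
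\begin{equation}\label{pack}
\sum_{(J,\xi)\in\cT_\delta}|J|\le|Q|/\delta .
\end{equation}

A point $y\in I$ is \emph{$\delta$-close} at $I$ if $\|\eta(y)-\xi\|\le1/(\delta|I|)$ for some tile $(J,\xi)$ with $J\supset I$. The same tile then works for all smaller intervals. We assign to $y$ a tile that works for the largest interval at which $y$ is $\delta$-close. If $\delta<1/|Q|$, every point is $\delta$-close at $Q$.

Given $\delta_0>\delta_1>\dots\to0$, we obtain the \emph{tile decomposition} $g=\sum_{l\ge0}g^l$. The part $g^l$ keeps the intervals at which $y$ is $\delta_l$-close but not $\delta_i$-close for any $i<l$.

\begin{lemma}\label{count}
Suppose each $y\in Z$ is given an interval $I(y)\ni y$ at which it is not $\delta$-close. Then for every interval $I'\subset Q$ and every $\xi\in\T$,
$$
\sum_{y\in Z:\ I(y)\subset I'}\min\Big(1,\frac1{|I(y)|\,\|\eta(y)-\xi\|}\Big)\lesssim\delta^{1/2}|I'|.
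$$
\end{lemma}

\begin{proof}
Let $R=\delta^{-1/2}$. It suffices to show that the set $Z'$ of those $y$ in the sum with $|I(y)|\|\eta(y)-\xi\|\le R$ has $O(R\delta|I'|)$ points. We may assume $Z'\ne\emptyset$. Partition $I'$ into the maximal intervals $J$ that contain no $I(y)$ with $y\in Z'$.

For $y\in Z'\cap J$ we have $I(y)\supset\hat J$, so $\|\eta(y)-\xi\|\le R/|\hat J|$. Cover this arc by $O(R)$ arcs of radius $1/|\hat J|$ with centres $\xi_i$ in it. Some $y'\in Z'$ has $I(y')\subset\hat J$. If $(\hat J,\xi_i)$ were dense, some tile whose interval contains $\hat J$ would have frequency within $(2R+2)/|I(y')|\le1/(\delta|I(y')|)$ of $\eta(y')$. This is excluded. Hence $|Z'\cap J|\lesssim R\delta|J|$.
\end{proof}

In the next two statements $N=0$ and $M=\eta$, so that $k(x,y)=e(\eta(y)x)$.

\begin{lemma}\label{anti}
In the setting of Lemma \ref{count}, every staged $f$ on $Q$ satisfies
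$$\sum_{y\in Z}s_{I(y)}(f;y)\lesssim\delta^{1/12}|Q|.$$
\end{lemma}

\begin{proof}
Choose children $J(y)$ of $I(y)$ and unimodular numbers $c(y)$ that linearize the sum. For $W\subset Z$ put
$$
G_W(x)=\sum_{y\in W}c(y)e(\eta(y)x)\frac{\one_{J(y)}(x)}{|J(y)|}.
$$
Expand $\|G_W\|_2^2$, sum the geometric series in $x$, and apply Lemma \ref{count} with $I'=I(y')$ and $\xi=\eta(y')$. This gives $\|G_W\|_2^2\lesssim\delta^{1/2}|Q|$.

The intervals at which $x$ is active are consecutive. So the sum in the lemma is at most $2\sum_x\max_t|G_{Z_t}(x)|$, where $Z_t=\{y\in Z:|I(y)|\ge t\}$.

Let $w_t(x)=\sum_{y\in Z_t}\one_{I(y)}(x)/|I(y)|$. Expanding the square gives $\|w_1\|_2^2\le2|Q|$. Put $\eps=\delta^{1/12}$. The points $x$ with $w_1(x)>1/\eps$ contribute $O(\eps|Q|)$.

The function $w_{|I(y)|}$ is constant on $I(y)$. Let $W_s$ be the set of $y$ for which this constant is at most $s\eps$. If $s=\lceil w_t(x)/\eps\rceil$, then $G_{W_s}(x)$ contains all terms of $G_{Z_t}(x)$, and its other terms have total modulus at most $4\eps$. So the remaining points $x$ contribute
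$$\lesssim\eps|Q|+\sum_{s\le\eps^{-2}+1}\|G_{W_s}\|_1\lesssim(\eps+\eps^{-2}\delta^{1/4})|Q|.\qedhere$$
\end{proof}

We say that $(f,g,\cJ)$ has \emph{density $\sigma$ and size $\tau$} if, for every $I\in\cJ$, we have $\ave{|f|}_I\le\sigma$, and $s_I(f;y)\le\tau\sigma$ for all $y$ active at $I$. Here $\sigma\le1$ and $\tau\le4$. By \eqref{triv}, size $4$ is automatic.

\begin{proposition}\label{one}
If $N=0$ and $(f,g,\cJ)$ has density $\sigma$ and size $\tau$, then for every $L\ge1$,
$$B_\cJ(f,g)\lesssim L\tau^{1/2}\sigma\|g\|_1+e^{-L}|Q|.$$
\end{proposition}

\begin{proof}
Suppose first that every $y$ is $\delta$-close wherever it is active. We claim that
\begin{equation}\label{trees}
B_\cJ(f,g)\lesssim\log(1/\delta)\,\tau^{1/2}\sigma\|g\|_1+\delta^{1/3}|Q|.
\end{equation}
Let $(J,\xi)$ be the tile of $y$, and put $\theta_y=\eta(y)-\xi$. There are $O(\log(1/\delta))$ intervals at which $y$ is active and $|I|\|\theta_y\|>\delta$. Their contribution is acceptable by \eqref{triv}.

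On the other intervals replace $e(\theta_yx)$ by $e(\theta_yy)$. The errors $O(|I|\|\theta_y\|)$ form a geometric series, with total $O(\delta|Q|)$. For each tile the form now factors as in Lemma \ref{mart}. The two functions are $fe(\xi\,\cdot)$ and the part of $g(y)e(\theta_yy)$ assigned to that tile. If some such $y$ is active at $I\in\cJ$, the means of $f_Ie(\xi\,\cdot)$ over the children of $I$ are $O((\tau+\delta)\sigma)$. Apply Lemma \ref{mart} on $J$ with $2\log(1/\delta)$ in place of $L$, and sum using \eqref{pack}. This gives \eqref{trees}.

In general, take the tile decomposition with $\delta_l=e^{-100(L+l)}$. The part $g^0$ is handled by \eqref{trees}. Let $l\ge1$, and let $Z$ be the set of $y$ such that $s_I(f;y)>\delta_{l-1}^{1/24}$ at some $I$ where $y$ is active in $g^l$. Lemma \ref{anti} gives $|Z|\lesssim\delta_{l-1}^{1/24}|Q|$. Apply \eqref{trees} with $\sigma=1$, separately to $g^l\one_Z$ and to $g^l\one_{Z^c}$. We get
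$$B(f,g^l)\lesssim\log(1/\delta_l)\,\delta_{l-1}^{1/48}|Q|,$$
and these bounds sum to $O(e^{-L}|Q|)$.
\end{proof}

We return to general $N$.

\begin{proposition}\label{pair}
Let $f$ be $\eps$-adapted to a $D$-pair, with $\eps\le1$. If $(f,g,\cJ)$ has density $\sigma$ and size $\tau$, then for every $L\ge D$,
$$
B_\cJ(f,g)\lesssim L^2(\tau+\eps)^{1/2}\sigma\|g\|_1+\eps\|f\|_1\max_{I\in\cJ}\ave{|g|}_I+e^{-L}|Q|.
$$
\end{proposition}

\begin{proof}
In \eqref{factor}, replace $e((N-n)(x)y)$ by $e((N-n)(x)x)$ and absorb this factor into $f$. Summing a geometric series for each $x$ gives the second term of the bound. The sizes change by $O(\eps\sigma)$.

Partition the points $y$ into $e^{O(L^2)}$ classes $\beta$, on each of which $|v(y)-v_\beta|_\infty\le e^{-3L}/D$. Absorb $e(u(x)\cdot v_\beta)$ into $f$, and expand $e(u(x)\cdot(v(y)-v_\beta))$ by (P2). Apply Proposition \ref{one} to each term, with $\eta=M-m$ and with $CL^2$ in place of $L$. The leading term has size $O(\tau+\eps+e^{-3L})$. The other terms have coefficients of total modulus $O(e^{-3L})$, and for them we use size $4$. Now sum over $\beta$.
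\end{proof}

\subsection*{Packets}
Let $f=\sum_S f^S$ be structured, and let $L$ be a positive integer. For each $S$, split the intervals of $\cJ$ inside $Q_S$ into the classes
$$2^{-i-1}<\ave{|f^S|}_I\le2^{-i},\qquad 0\le i<2L,$$
and a \emph{light} class, with $i=2L$, on which $\ave{|f^S|}_I\le2^{-2L}$. A \emph{packet} $P$ consists of $S$, a class, and a maximal interval $Q_P$ of that class. Put $\sigma_P=2^{-i}$, and let $\cJ_P$ be the members of the class inside $Q_P$. Since the $f^S$ have disjoint supports,
\begin{equation}\label{packets}
\sum_{P\text{ not light}}\sigma_P|Q_P|\lesssim L\|f\|_1,\qquad\sum_{P\text{ light}}\sigma_P|Q_P|\le e^{-L}\sum_S|Q_S|,\qquad\sum_P|Q_P|\lesssim L\sum_S|Q_S|.
\end{equation}

\begin{proof}[Proof of Proposition \ref{SE}]
Take $L=\lceil C(D+\log(e/\sigma\sigma'))\rceil$. Proposition \ref{pair}, applied on $Q_P$ with size $4$, gives
$$B_{\cJ_P}(f^S,g)\lesssim(L^2\sigma_P\sigma'+e^{-L})|Q_P|.$$
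Sum over packets, using \eqref{packets} and $\|f\|_1\le\sigma|Q|$.
\end{proof}

\section{Uniform estimate}

Uniformity says that sizes are small on average at each single scale. To gain from Proposition \ref{pair} we need them small at all scales at once. Proposition \ref{max} gives this at points that follow one fixed pair. Proposition \ref{cover} reduces exponentially many pairs to polynomially many.

\subsection*{A maximal estimate}
\begin{proposition}\label{max}
Let $f$ be $\gamma$-uniform on $Q$, and let $(n,m)$ be a $D$-pair. Let $s^*(y)$ be the maximum of $s_I(f;y)$ over the intervals with $y\in I\subset Q$ and $\|M(y)-m(y)\|\le e^D/|I|$, or $0$ if there are none. Then
$$\sum_{y\in Q}s^*(y)\lesssim D^3\gamma^{1/6}|Q|.$$
\end{proposition}

\begin{proof}
Take the tile decomposition $f=\sum f^l$ with respect to $N'=N-n$, with $\delta_l=(\gamma e^{-C_0(D+l)})^4$. Put $\gamma_l=\gamma e^{-l}$. If $C_0$ is large, then for every $c$ bounded by $1$ and supported on the points active at $I$ in $f^l$,
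\begin{equation}\label{single}
\sum_{y\in I}\ \sup_{\|\xi\|\le e^D/|I|}\Big|\frac1{|I|}\sum_{x\in I}c(x)e\big(N(x)y+(m(y)+\xi)x\big)\Big|\le\gamma_l|I|.
\end{equation}
For $l=0$ this is uniformity. For $l\ge1$, write the phase as $N'(x)y+u(x)\cdot v(y)+\xi x$. Choose $\xi_0$ within $1/|I|$ of $\xi$ from a net of $O(e^D)$ points, and fix $x_I\in I$. Expand $e(u\cdot v)$ and $e((\xi-\xi_0)(x-x_I))$ in power series. At a cost $e^{O(D)}$ we are left with sums $\sum_{y\in I}|\ave{c'e(N'(\cdot)y)}_I|$, where $|c'|\le|c|$ and $c'$ does not depend on $y$. By Cauchy--Schwarz and Lemma \ref{count}, each is $O(\delta_{l-1}^{1/4}|I|)$. This proves \eqref{single}.

Fix $l$ and write $f=f^l$, $\delta=\delta_l$, $\tau=\gamma_l^{1/5}$, $L=D+\log(1/\gamma_l)$. It suffices to show that $\sum_ys^*(y)\lesssim L^3\tau|Q|$.

By \eqref{pack}, at most $\tau|Q|$ points $y$ lie in the intervals of more than $1/(\delta\tau)$ tiles. We discard these $y$, since $s^*\le1$, and consider only intervals that contain some remaining $y$.

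\emph{Labels.} Let $\xi_x$ be the frequency of the tile of $x$, and put $\theta_x=N'(x)-\xi_x$. The label $\alpha(x)$ records the tile of $x$, the vector $u(x)$ to accuracy $\tau/D$, and the number $f(x)e(\theta_xx)$ to accuracy $\tau$. There are numbers $c(\alpha,y)=O(1)$ such that
\begin{equation}\label{label}
f(x)e\big(N(x)y+m(y)x\big)=c(\alpha(x),y)+O(\tau)\qquad\text{if }\|\theta_x\|\,|x-y|\le\tau .
\end{equation}
The points active at any one interval carry at most $K$ labels, with $\log K\lesssim L^2$.

\emph{Stopping intervals.} Define a family $\cS$, starting from $Q$. The stopping children of $P\in\cS$ are the maximal $I\subsetneq P$ in which more than $\tau|I|$ points are active at exactly one of $P$ and $I$. Each point changes activity at most twice, so $\sum_\cS|P|\lesssim|Q|/\tau$.

Fix $P\in\cS$. Give the points inactive at $P$ a dummy label, with $c=0$. For $J\subset P$ let $\pi_J$ be the distribution of the label on $J$. Define a family $\cS(P)$, starting from $P$. The stopping children of $P'\in\cS(P)$ are the maximal $J\subsetneq P'$ with $\|\pi_J-\pi_{P'}\|_1>\tau$. Complete them by singletons to a partition of $P'$. Let $H$ denote Shannon entropy, which vanishes for singletons. Pinsker's inequality, with sums over the stopping children, gives
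$$
\frac{\tau^2}2\sum_J|J|\le|P'|H(\pi_{P'})-\sum_J|J|H(\pi_J).
$$
Telescoping, $\sum_{\cS(P)}|P'|\lesssim L^2\tau^{-2}|P|$.

\emph{Good intervals.} Given $I$, let $P$ be the smallest member of $\cS$ containing it, and let $P'$ be the smallest member of $\cS(P)$ containing it. Call $I$ \emph{good} if both of the following hold:
\begin{itemize}
\item[(a)] at most $\tau|I|$ points $x$ active at $I$ have $|I|\|\theta_x\|>\tau$;
\item[(b)] the members of $\cS(P)$ strictly inside $I$ and of length at least $\tau e^{-D}|I|/4$ cover at most $\tau|I|$ points.
\end{itemize}
An active point has $|I|\|\theta_x\|\le1/\delta$, so each $x$ is counted in (a) for $O(L)$ intervals. Each member of $\cS(P)$ is counted in (b) for $O(L)$ intervals. Hence the intervals that are not good have total length $O(L^3\tau^{-4}|Q|)$.

Let $I$ be good, let $y\in I$, and suppose $\|M(y)-m(y)\|\le e^D/|I|$. Partition $I$ into intervals $J$ of the largest length not exceeding $\max(1,\tau e^{-D}|I|)$. On each $J$, the factor $e((M-m)(y)x)$ is constant up to $O(\tau)$. By (b), the $J$ with $\|\pi_J-\pi_{P'}\|_1>\tau$ cover at most $\tau|I|$ points. Together with (a), \eqref{label} and the definition of $\cS$, this gives
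$$
s_I(f;y)\le\Big|\sum_\alpha c(\alpha,y)\pi_{P'}(\alpha)\Big|+O(\tau).
$$
Let $I^*\supset I$ be the largest good interval with the same $P$ and $P'$. By the same facts, the last sum equals
$$\ave{f_{I^*}\,e(N(\cdot)y+m(y)\,\cdot)}_{I^*}+O(\tau).$$
For fixed $P,P'$ the intervals $I^*$ are disjoint, so their total length is $O(L^2\tau^{-3}|Q|)$.

Now apply \eqref{single} to every $I^*$. Apply it also to every interval that is not good, once for each child. We obtain $\sum_y s^*(y)\lesssim(\tau+L^3\tau^{-4}\gamma_l)|Q|$, as required.
\end{proof}

\subsection*{A multi-scale form of Chang's lemma}
The \emph{span} of $\xi_1,\dots,\xi_s$ is the set of sums $\sum\kappa_i\xi_i$ with $\kappa_i\in\{0,\pm1\}$.

\begin{lemma}\label{chang}
Let $F$ be staged on $Q_0$, with $\sigma/2<\ave{|F|}_{Q_0}\le\sigma$. Let $L\ge1$, $\sigma\ge e^{-2L}$, $e^{-L}\le\tau\le1$, and $d=\lceil L\tau^{-4}\rceil$. Call $(J,\xi)$ \emph{large} if $\hat J\subset Q_0$ and $|\ave{F_{\hat J}\,e(\xi\,\cdot)}_J|\ge\tau\sigma$.

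Then there are a set $\Omega\subset Q_0$ and a family of \emph{nodes} $Y$, each consisting of an interval $Q_Y\subset Q_0$ and at most $d$ frequencies, with the following properties. First, $|\Omega|\lesssim\tau|Q_0|$ and $\sum_Y|Q_Y|\lesssim d|Q_0|$. Second, if $(J,\xi)$ is large and $\hat J\not\subset\Omega$, then $\xi$ is within $4^d/|J|$ of the span of some node with $Q_Y\supset\hat J$.
\end{lemma}

\begin{proof}
Go through the intervals $J$ by decreasing length. The \emph{predecessors} of $J$ are the pairs already selected whose intervals contain $J$. As long as possible, select a large $(J,\xi)$ such that $J$ has fewer than $d$ predecessors and $\xi$ is more than $4^d/|J|$ away from the span of their frequencies. Its \emph{generation} is one plus the number of predecessors. Intervals of the same generation are disjoint.

Each selected $(J,\xi)$ gives a node, consisting of $\hat J$, the frequency $\xi$ and the frequencies of its predecessors. Add the node $Q_0$ with no frequencies. Let $\Omega$ be the union of the parents of the intervals of generation $d$. Only the bound on $|\Omega|$ needs proof.

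For $x\in Q_0$, list the selected pairs $(J_s,\xi_s)$ with $x\in J_s$ by generation. Choose unimodular $c_s$, depending only on the pair, with $c_s\ave{F_{\hat J_s}e(\xi_s\cdot)}_{J_s}\ge\tau\sigma$. Put
$$X_t(x)=\sum_{s\le t}c_se(\xi_sx),\qquad X=\max_{t\le d}|X_t|,$$
where missing terms are zero. The indices $s$ for which $x$ is active at $\hat J_s$ are consecutive. Therefore
\begin{equation}\label{ch1}
\tau\sigma d\,|\Omega|\le4\tau\sigma\sum_{\text{selected}}|J|\le8\sum_x|F(x)|X(x).
\end{equation}

Let $\lambda>0$ and $\omega\in\{\pm1,\pm i\}$. By convexity, $e^{\lambda\operatorname{Re}\omega X_t}\le(\cosh\lambda)^dR_t$, where
$$R_t(x)=\prod_{s\le t}\big(1+\tanh\lambda\cdot\operatorname{Re}(\omega c_se(\xi_sx))\big).$$
On an interval $J$ of generation $s$, the function $R_{s-1}$ is a trigonometric polynomial. Its frequencies lie in the span of the predecessors, and its coefficients have total modulus at most $2^{s-1}$. By the selection rule, $|\sum_{x\in J}(R_s-R_{s-1})|\le2^{s-1}4^{-d}|J|$. Hence $\ave{R_t}_{Q_0}\le2$.

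The probability measure proportional to $|F|$ is at most $2/\sigma$ times the uniform one. Let $\bar X$ be the mean of $X$ for this measure. Jensen's inequality gives
$$\lambda\bar X/\sqrt2\le\log(16d/\sigma)+\lambda^2d/2.$$
Optimizing in $\lambda$, we get $\bar X\lesssim(dL)^{1/2}$. Then \eqref{ch1} yields $|\Omega|\lesssim\tau^{-1}(L/d)^{1/2}|Q_0|\le\tau|Q_0|$.
\end{proof}

\subsection*{Reducing the number of pairs}
\begin{proposition}\label{cover}
Let $0<\tau\le1$, let $f$ be $(D,\tau)$-structured on $Q$, and let $g$ be staged on $Q$. Then $g=g^0+\sum_Yg^Y$, where
$$B(f,g^0)\lesssim D^6\tau^{1/3}|Q|.$$
Each $g^Y$ is staged on an interval $Q_Y\subset Q$ and is $e^{D'}$-adapted to a $D'$-pair, with
$$
D'\lesssim(D/\tau)^6,\qquad\sum_Y|Q_Y|\lesssim(D/\tau)^6|Q|.
$$
\end{proposition}

\begin{proof}
Split each $f^S$ further, so that the vector $u$ of its pair is constant up to $\tau/D$ on its support. Then $\sum_S|Q_S|\le\tau e^L|Q|$ for an integer $L$ with $D+\log(1/\tau)\le L\lesssim(D+\log(1/\tau))^2$. Put
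$$\eta_S=M-m_S,\qquad F^S(x)=f^S(x)e((N-n_S)(x)x).$$
By \eqref{factor}, for $y\in I$,
\begin{equation}\label{sz}
s_I(f^S;y)\le\max_{\hat J=I}|\ave{F^S_I\,e(\eta_S(y)\,\cdot)}_J|+O\big(\tau\ave{|f^S|}_I\big).
\end{equation}

Form the packets of $f$, with $\cJ$ the family of all intervals. By Proposition \ref{pair} and \eqref{packets}, the light packets contribute $O(L^2\tau|Q|)$ to $B(f,g')$ for any part $g'$ of $g$. From now on we consider only the other packets.

For each packet $P$, apply Lemma \ref{chang} to $F^S$ on $Q_P$, with $\sigma=\sigma_P$. We obtain a set $\Omega_P$ and a family of nodes. Call $y$ \emph{saturated} for $P$ at $I\in\cJ_P$ if $y\in I\setminus\Omega_P$ and $(J,\eta_S(y))$ is large for some child $J$ of $I$. Let $I_P(y)$ be the largest such $I$, or the empty set if there is none.

Choose each packet independently with probability $\min(1,\sigma_P/\tau)$. Let $I_*(y)$ be the largest of the sets $I_P(y)$ with $P$ chosen, or the empty set if no packet is chosen. Put
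$$W_P=\{y:I_P(y)\not\subset I_*(y)\}.$$
Fix $y$, and order the packets with $I_P(y)\ne\emptyset$ by decreasing $I_P(y)$. If $y\in W_P$, then neither $P$ nor any earlier packet is chosen. In particular this can only happen when $\sigma_P<\tau$, and then
$$\sigma_P\Pr(y\in W_P)\le\tau\Pr(P\text{ is the first chosen packet}).$$
The events on the right are disjoint. By Markov's inequality and \eqref{packets}, some choice satisfies both
\begin{equation}\label{sample}
\sum_P\sigma_P|W_P|\lesssim\tau|Q|,\qquad\sum_{P\text{ chosen}}|Q_P|\lesssim L\tau^{-1}|Q|.
\end{equation}

Let $g^0$ be the part of $g$ that keeps the intervals not contained in $I_*(y)$. Fix a packet $P$. If $y\notin W_P\cup\Omega_P$, then $y$ is not saturated at any $I\in\cJ_P$ where it is active in $g^0$. By \eqref{sz}, these points have size $O(\tau)$. For the other points use size $4$. Proposition \ref{pair} gives
$$
B_{\cJ_P}(f^S,g^0)\lesssim L^2\sigma_P\big(\tau^{1/2}|Q_P|+|W_P|+|\Omega_P|\big)+e^{-L}|Q_P|.
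$$
By \eqref{packets} and \eqref{sample}, the sum over $P$ is $O(L^3\tau^{1/2}|Q|)=O(D^6\tau^{1/3}|Q|)$.

Finally, suppose that $I_*(y)=I_P(y)\neq\emptyset$ with $P$ chosen. There are a node $Y$ of $P$ with $Q_Y\supset I_*(y)$, and coefficients $\kappa_s(y)\in\{0,\pm1\}$ for its frequencies $\xi_s$, such that
$$
\Big\|M(y)-m_S(y)-\sum_s\kappa_s(y)\xi_s\Big\|\le4^{d+1}/|I_*(y)|.
$$
Assign $y$ to one such node, and let $g^Y$ keep its intervals inside $I_*(y)$. Extend the $\kappa_s$ by zero. By (P1), $g^Y$ is $e^{D'}$-adapted to the $D'$-pair $(n_S,m_S+\sum\kappa_s\xi_s)$, where $D'=D+2d+2$. By \eqref{sample}, the nodes of the chosen packets have total length $O(dL\tau^{-1}|Q|)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{UE}]
Let $\tau_2=\gamma^{c_0}$, with $c_0\in(0,1)$ to be chosen, and let $\tau_1=\tau_2^{1/200}$. Apply Proposition \ref{cover} with $\tau_1$. Then
$$B(f,g^0)\lesssim D^6\tau_1^{1/3}|Q|.$$
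Fix $Y$ and restrict everything to $Q_Y$. The part $g^Y$ is $e^{D_1}$-adapted to a $D_1$-pair $(n,m)$, with $D_1\lesssim(D/\tau_1)^6$. Put $L=D_1+\log(1/\gamma)$.

Each $y$ is active in $g^Y$ at only $O(L)$ intervals with $|I|\|M(y)-m(y)\|>\gamma$. Since $f$ is $\gamma$-uniform, \eqref{triv} and Proposition \ref{max} bound their contribution by
\begin{equation}\label{t1}
O\big(LD_1^3\gamma^{1/6}|Q_Y|\big).
\end{equation}

The remaining part $g'$ of $g^Y$ is $\gamma$-adapted to $(n,m)$. In particular it is $(D_1,\tau_2)$-structured on $Q_Y$, with a single piece. The mirror image of Proposition \ref{cover} gives $f=f^0+\sum_Xf^X$ on $Q_Y$, with
\begin{equation}\label{t2}
B(f^0,g')\lesssim D_1^6\tau_2^{1/3}|Q_Y|.
\end{equation}
Each $f^X$ is $e^{D_2}$-adapted to a $D_2$-pair on $Q_X$, where $D_2\lesssim(D_1/\tau_2)^6$ and $\sum_X|Q_X|\lesssim(D_1/\tau_2)^6|Q_Y|$.

Let $Z$ be the set of $x$ such that $s_I(g';x)>\gamma^{1/12}$ at some $I$ where $x$ is active in $f^X$. Since $g'$ is $\gamma$-uniform, the mirror image of Proposition \ref{max} gives $|Z|\lesssim D_2^3\gamma^{1/12}|Q_X|$. Now apply the mirror image of Proposition \ref{pair} on $Q_X$, with the pair $(n,m)$, $\eps=\gamma$ and $\sigma=1$. Use size $4$ for $f^X\one_Z$ and size $\gamma^{1/12}$ for $f^X\one_{Z^c}$. We obtain
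\begin{equation}\label{t3}
B(f^X,g')\lesssim L^2D_2^3\gamma^{1/24}|Q_X|.
\end{equation}

Sum \eqref{t1}, \eqref{t2} and \eqref{t3} over $X$ and $Y$. With $C$ independent of $c_0$, this gives
$$
B(f,g)\lesssim D^C\big(\tau_1^{1/3}+\tau_1^{-42}\tau_2^{1/3}+\tau_2^{-C}\gamma^{1/25}\big)|Q|.
$$
For $c_0$ small enough, each of the three terms is a positive power of $\gamma$. This proves the uniform estimate and completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
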